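\documentclass{amsproc}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\LL}{\mathfrak{L}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}
\title[Photon spheres in stationary vacuum spacetimes]{Uniqueness of photon spheres in stationary vacuum spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{General relativity, photon sphere, stationary spacetimes, staticity, maximal hypersurfaces, trapped null geodesics}

\begin{abstract}
We prove that a stationary asymptotically flat vacuum exterior of dimension at least four, bounded by a time-independent photon surface, is the region outside the Schwarzschild photon sphere. Staticity, axisymmetry and connectedness of the boundary are not assumed, and ergoregions are allowed. As a consequence, the light trapped by an ultracompact body can be confined to a hypersurface around the body only in the Schwarzschild case.
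\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}
For $n\geq3$ and $m>0$, the $(n+1)$-dimensional Schwarzschild metric is
\begin{align}\label{schwarz}
-\overline N^{2}dt^{2}+\overline N^{-2}dr^{2}+r^{2}\Omega,\qquad \overline N^2=1-\frac{2m}{r^{n-2}},
\end{align}
where $\Omega$ is the metric of the unit sphere $\mathbb S^{n-1}$. A light ray emitted tangentially from the cylinder $\{r^{n-2}=nm\}$ never leaves it. This \emph{photon sphere} determines the edge of the black hole's shadow and is a basic obstruction to the decay of waves. In the Kerr family it is destroyed by any amount of rotation, and the trapped rays then fill a region with non-empty interior, see \cite{CJ}.

Claudel, Virbhadra and Ellis \cite{CVE} introduced photon surfaces in general spacetimes and raised the question of their existence beyond spherical symmetry. Cederbaum \cite{Ced} proved the first uniqueness theorem: a \emph{static} asymptotically flat vacuum spacetime which is regularly foliated by its lapse, and bounded by a photon surface of constant lapse, is Schwarzschild. Cederbaum and Galloway \cite{CG1} removed the foliation hypothesis and allowed several components. Higher dimensions, time-dependent equipotential photon surfaces and other methods of proof are treated in \cite{CCF,CG2,Jahns,Raulot}. Yoshino \cite{Yoshino} conjectured, on perturbative evidence, that the lapse need not be assumed constant.

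In all of these works rotation is excluded by hypothesis. Cederbaum already stressed the need to understand the stationary case, and expected that non-static stationary spacetimes have no photon spheres, see the footnotes to Sections 1 and 2.1 of \cite{Ced}. Gal'tsov and Kobialko \cite{GK} note the lack of a general theorem for stationary spacetimes. They also recall that the photon sphere survives in the non-static NUT spacetimes, so that a proof has to be global. We are aware only of local results in this direction, such as \cite{CGM}.

We settle the stationary case. In Section \ref{sec:setup} we define \emph{stationary exteriors}. These are stationary asymptotically flat vacuum spacetimes with a time-independent inner boundary, no part of which lies behind a horizon. Section \ref{sec:proof} contains the proof of our main result.

\begin{theorem}\label{thm:intro}
Let $(\LL^{n+1},\fg)$, $n\geq3$, be a stationary exterior whose possibly disconnected boundary is a photon surface. Then $(\LL^{n+1},\fg)$ is isometric to the region $\{r^{n-2}\geq nm\}$ of a Schwarzschild spacetime of mass $m>0$.
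\end{theorem}

The topology is arbitrary, and the stationary Killing field may a priori be spacelike in places, even on the boundary. The theorem has no counterpart for horizons, which can rotate and, for $n=4$, are not even determined by mass and angular momenta \cite{ER}.

One might hope for rotating photon spheres in a weaker sense, namely hypersurfaces which carry all trapped light although not every tangent ray is trapped. In Section \ref{sec:trapped} we exclude these as well. We call a boundary \emph{strictly trapping} if all light emitted tangentially from it falls inwards. This is an open condition which expresses that the enclosed body is ultracompact.

\begin{theorem}\label{thm:thick}
Let $(\LL^{n+1},\fg)$, $n\geq 3$, be a simply connected stationary exterior with connected, strictly trapping boundary. Then $\LL^{n+1}$ contains trapped light rays. Suppose that all of them lie in a connected hypersurface $P$ in the interior of $\LL^{n+1}$ which bounds a smaller stationary exterior. Then this smaller exterior is Schwarzschild and $P$ is its photon sphere.
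\end{theorem}

The main step towards Theorem \ref{thm:intro} is to show that a photon surface forces the spacetime to be static. We follow the strategy which Sudarsky and Wald \cite{SW} devised for non-rotating horizons. It requires a maximal slice, provided in their setting by Chru\'sciel and Wald \cite{CW}. We need a maximal slice with a \emph{free boundary} on the photon surface; for such problems in Minkowski space see Lambert \cite{Lambert}. We construct it by modifying Bartnik's gradient estimate \cite{Bartnik}, so that it keeps the slice both uniformly spacelike and uniformly transverse to the Killing field. The second property is not automatic in an ergoregion. Umbilicity of the boundary enters both this estimate and the subsequent integral identity.

Staticity does not immediately give a constant lapse on the boundary. We bridge this gap with a variant of the neck construction of \cite{CG1} and the doubling argument of Bunting and Masood-ul-Alam \cite{BMuA}. Theorem \ref{thm:thick} comes from a winding number argument in phase space which uses neither symmetry nor field equations. It is in the spirit of Conley's theory \cite{Conley} and of the degree arguments for axisymmetric light rings in \cite{CBH,CH}.

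We make no uniqueness claim for dynamical spacetimes. We also do not prove that, outside the Schwarzschild case, the trapped rays always fill an open set.

\section{Setup and definitions}\label{sec:setup}
All objects are smooth up to the boundary unless stated otherwise. We write $f=\OO(|x|^{-\beta})$ if $|\partial^jf|\leq C_j|x|^{-\beta-j}$ for all $j\geq0$.

\begin{definition}[Stationary exterior]\label{def:ext}
Let $M$ be a connected $n$-manifold with compact non-empty boundary which is the union of a compact set and an end $\{x\in\R^n:|x|>r_0\}$. Let $g$ be a Riemannian metric, $N>0$ a function and $Y$ a vector field on $M$. We call
\begin{align}\label{metric}
\LL=\R\times M,\qquad \fg=-N^2dt^2+g_{ij}(dx^i+Y^idt)(dx^j+Y^jdt)
\end{align}
a \emph{stationary exterior} if the following conditions hold.
\begin{enumerate}
\item[(a)] $\fg$ is Ricci flat and $\partial\LL=\R\times\partial M$ is timelike.
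\item[(b)] For some $m\in\R$,
\begin{align}\label{AF}
\begin{split}
g_{ij}&=\Big(1+\tfrac{2m}{n-2}|x|^{2-n}\Big)\delta_{ij}+\OO(|x|^{1-n}),\\
N&=1-m|x|^{2-n}+\OO(|x|^{1-n}),\qquad Y=\OO(|x|^{1-n}).
\end{split}
\end{align}
\item[(c)] For all $x,y\in M$ there is a future directed timelike curve in $\LL$ from $\R\times\{x\}$ to $\R\times\{y\}$.
\end{enumerate}
\end{definition}

For $n=3$, \eqref{AF} is the usual normal form of a stationary asymptotically flat vacuum end \cite{BS,KM}. Condition (c) says that every point can exchange signals with the asymptotic region. It holds automatically if the Killing field $T:=\partial_t$ is timelike everywhere, which we do not assume. The regions $\{r\geq r_1\}$, $r_1>r_+$, of the Kerr spacetimes are examples.

\subsection{Photon surfaces and trapped light}
For a timelike hypersurface $P$ with induced metric $p$ and unit normal $\nu$, we put $\fh(X,X'):=\langle D_X\nu,X'\rangle$. Here $\langle\cdot,\cdot\rangle=\fg$, and $D$ is the connection of $\fg$. On a boundary, $\nu$ always points into the manifold.

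\begin{definition}
A timelike hypersurface $P$ is a \emph{photon surface} if it contains every null geodesic which is somewhere tangent to it. A timelike boundary is \emph{strictly trapping} if $\fh(X,X)<0$ for all null vectors $X\neq0$ tangent to it. A null geodesic in $\LL$ is \emph{trapped} if $t$ takes all real values on it and its projection to $M$ is relatively compact.
\end{definition}

Strictly trapping boundaries are a strict version of the transversely trapping surfaces of \cite{YIST}. In \eqref{schwarz}, the cylinders with $2m<r^{n-2}<nm$ are of this kind.

A timelike hypersurface is a photon surface exactly when it is totally umbilic \cite{CVE}. In vacuum, the Codazzi and Gau{\ss} equations then give
\begin{align}\label{umbilic}
\fh=k\,p,\qquad \Scal_p=n(n-1)k^2,
\end{align}
where $k$ is constant on each component, see \cite[Proposition 3.3]{Ced}.

We will use two known theorems. The first is due to Schoen and Yau \cite{SY,Schoen} for $n\leq7$. For arbitrary $n$ it follows from \cite[Corollary 1.6]{BW} after a small conformal change which makes the scalar curvature positive.

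\begin{theorem}[Positive mass theorem]\label{thm:PMT}
Let $(X^n,\gamma)$ be a complete, connected, scalar flat manifold without boundary, consisting of a compact set and finitely many ends of the form $\{x\in\R^n:|x|>r_0\}$. Suppose that on the $j$-th end $\gamma=(1+\frac{2m_j}{n-2}|x|^{2-n})\delta+\OO(|x|^{2-n-\varepsilon})$ for some $\varepsilon>0$. Then all masses $m_j$ are non-negative.
\end{theorem}

The second is proved in \cite{CG1} for $n=3$ and in \cite[Section 4]{CG2} for all $n\geq 3$, see also \cite{Jahns}. It too rests on the positive mass theorem.

\begin{theorem}[Cederbaum \& Galloway]\label{thm:CG}
Let $(\LL,\fg)$ be a stationary exterior with $Y=0$. Suppose that $\partial\LL$ is a photon surface on which $N$ is locally constant and $\nu(N)>0$. Then $(\LL,\fg)$ is isometric to the region $\{r^{n-2}\geq nm\}$ of \eqref{schwarz}, with $m>0$.
\end{theorem}

\subsection{Notation and conventions}\label{sec:notation}
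We put $M_R:=M\setminus\{|x|>R\}$ and $S_R:=\{|x|=R\}$. Functions on $M$ are also regarded as $t$-independent functions on $\LL$. For $x\in M$ and $\xi$ in the open convex set
\[
\mathcal C_x:=\{\xi\in T_x^*M: N|\xi|_g<1+\xi(Y)\},
\]
let
\[
F(x,\xi):=-\sqrt{(1+\xi(Y))^2-N^2|\xi|_g^2},\qquad A(x,\xi):=\partial_\xi F(x,\xi)\in T_xM.
\]
Then $A(x,0)=-Y$. Also $F=-N\sqrt{-\fg^{-1}(dt-\xi,dt-\xi)}$, so $\partial_\xi^2F$ is positive definite by the reverse Cauchy--Schwarz inequality. Note that $\mathcal C_x$ is unbounded wherever $T$ is not timelike.

We call a function $u$ \emph{spacelike} if $du\in\mathcal C_x$ at all points $x$ of its domain. In this case $t-u$ increases along future directed timelike curves, and the graph $G=\{t=u\}$ is a spacelike hypersurface. We denote its future unit normal by $\eta$, its second fundamental form by $K(X,X')=\langle D_X\eta,X'\rangle$ and its mean curvature by $H$. The projection of $\eta$ to $M$ is $N^{-1}A(x,du)$. Hence
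\begin{align}\label{H}
NH=\dv_gA(x,du),
\end{align}
and $G$ meets $\partial\LL$ orthogonally if and only if $A(x,du)$ is tangent to $\partial M$. If it does, then $\nu$ is the inward conormal of $\partial G$. If moreover $\partial\LL$ is a photon surface, then
\begin{align}\label{key}
K(X,\nu)=-\fh(X,\eta)=-k\langle X,\eta\rangle=0\qquad\text{for all }X\in T\partial G.
\end{align}

\begin{lemma}\label{lem:osc}
For every compact $E\subset M$ there are constants $R_E$ and $C_E$ such that $\operatorname{osc}_Eu\leq C_E$ for all spacelike functions $u$ on $M_R$ with $R\geq R_E$.
\end{lemma}
\begin{proof}
If a future directed timelike curve in $\R\times M_R$ runs from $(0,x)$ to $(\tau,y)$, then $u(y)-u(x)<\tau$. Fix $y$. By (c), for each $x\in E$ there are such curves from the orbit of $x$ to that of $y$ and back. Being timelike is an open condition, so the same $\tau$ and $R$ work for all points near $x$. Finitely many such neighborhoods cover $E$.
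\end{proof}

\section{Proof of the main theorem}\label{sec:proof}
We prove Theorem \ref{thm:intro} in the following form, which also identifies the mass.

\begin{theorem}\label{thm:main}
Let $(\LL,\fg)$ be a stationary exterior whose boundary $P$ is a photon surface with mean curvature $\mathfrak H$. Then $P$ is connected, $\mathfrak H$ is a positive constant, and $(\LL,\fg)$ is isometric to the region $\{r^{n-2}\geq nm\}$ of \eqref{schwarz}, where
\[
m=\frac1n\bigg(\frac{\sqrt{n(n-2)}}{\mathfrak H}\bigg)^{n-2}.
\]
\end{theorem}

The hypotheses of this theorem are in force throughout the section. We put $\alpha:=n-\frac52$.

\begin{Prop}[Free boundary maximal slice]\label{prop:max}
There is a spacelike function $u$ on $M$ with $u=\OO(|x|^{-\alpha})$ whose graph has $H=0$ and meets $P$ orthogonally.
\end{Prop}
\begin{proof}
We first arrange that the slices $\{t=\text{const}\}$ meet $P$ orthogonally. Let $d$ be the $g$-distance to $\partial M$ and $\omega$ its differential. The covector $\omega$ is spacelike on $P$, because $P$ is timelike. Put $b:=\fg^{-1}(dt,\omega)/\fg^{-1}(\omega,\omega)$ near $P$. On $P$, the covector $dt-b\omega$ is orthogonal to $\omega$, and $dt-\theta b\omega$ is timelike for $0\leq\theta\leq1$. Hence $\theta b\omega\in\mathcal C_x$ for $-\delta\leq\theta\leq1$ and some $\delta>0$.

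Choose $\chi\in C_c^\infty([0,\infty))$ with $\chi(0)=0$, $\chi'(0)=1$ and $-\delta\leq\chi'\leq1$. For small $\varepsilon$, the function $u_0:=\varepsilon b\,\chi(d/\varepsilon)$ is spacelike, has compact support, and its graph is orthogonal to $P$. We replace $t$ by $t-u_0$. From now on $Y$ is tangent to $\partial M$, and the unit normal $Z:=N^{-1}(T-Y)$ of the slices is tangent to $P$.

For $s\in[0,1]$ and large $R$ we consider spacelike solutions of
\begin{align}\label{BVP}
\begin{cases}
\dv_g\big(A(x,du)+Y\big)=s\dv_gY&\text{in }M_R,\\
A(x,du)\text{ is tangent to }\partial M&\text{on }\partial M,\\
u=0&\text{on }S_R.
\end{cases}
\end{align}
For $s=0$ there is the solution $u=0$. By \eqref{H}, the graph of any solution has mean curvature $H=-(1-s)N^{-1}\dv_gY$. We regard this as a $t$-independent function on $\LL$. Below, $c$ and $C$ denote positive constants independent of $s$, $R$ and $u$.

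\subsubsection*{The height estimate}
In the end we use Euclidean norms. Fix $r_1$ so large that, for $|x|\geq r_1$, we have $\{|\xi|\leq\frac12\}\subset\mathcal C_x\subset\{|\xi|\leq2\}$, and $\partial_\xi^2F\geq\frac12$ if $|\xi|\leq\frac14$. By convexity of $F$, the quantity $\xi(A(x,\xi)+Y)$ is non-negative for all $x\in M$. For $|x|\geq r_1$ it is at least $\xi(A(x,\xi/8)+Y)\geq|\xi|^2/16$. Multiplying \eqref{BVP} by $u$ and integrating by parts therefore gives
\[
c\int_{M_R\setminus M_{r_1}}|du|^2\leq\bigg|\int_{M_R}du(Y)\bigg|.
\]
Let $\zeta$ be a cutoff function which equals $1$ on $M_{r_1}$ and is supported in $M_{2r_1}$, and fix $x_0\in M_{r_1}$. By Lemma \ref{lem:osc},
\[
\bigg|\int du(\zeta Y)\bigg|=\bigg|\int(u-u(x_0))\dv_g(\zeta Y)\bigg|\leq C.
\]
Since $Y\in L^2$ by \eqref{AF}, the contribution of $(1-\zeta)Y$ can be absorbed on the left. We extend $u$ by zero and obtain from Hardy's inequality that
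\[
\int_{|x|\geq r_1}\frac{u^2}{|x|^2}\leq C\int_{|x|\geq r_1}|du|^2\leq C.
\]
Let $0<\varepsilon<1$ and suppose that $|u(x)|\geq\varepsilon|x|$ at a point with $|x|\geq2r_1$. As $|du|\leq2$, the ball of radius $\varepsilon|x|/4$ around $x$ contributes at least $c\varepsilon^{n+2}|x|^n$ to the left-hand side. Consequently $|u|\leq\varepsilon r_2$ on $S_{r_2}$ whenever $r_2$ is large in terms of $\varepsilon$.

In the end, the equation in \eqref{BVP} has the form $a^{ij}(x,du)\partial_i\partial_ju+f(x,du)=0$, where for $|\xi|\leq\frac14$
\begin{align}\label{coeff}
|a^{ij}-\delta^{ij}|\leq C(|\xi|+|x|^{2-n}),\qquad |f|\leq C(|x|^{-n}+|x|^{1-n}|\xi|).
\end{align}
On $\{r_2\leq|x|\leq R\}$ consider
\[
\beta:=\Lambda(|x|^{-\alpha}-R^{-\alpha}),\qquad\Lambda:=2\varepsilon r_2^{1+\alpha}.
\]
Then $|d\beta|\leq2\alpha\varepsilon$, and the Euclidean Laplacian of $\beta$ is $-\frac\alpha2\Lambda|x|^{\frac12-n}$. If $\varepsilon$ is small and $\Lambda\geq1$, then \eqref{coeff} gives
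\[
a^{ij}(x,\pm d\beta)\partial_i\partial_j\beta+|f(x,\pm d\beta)|\leq\Lambda|x|^{\frac12-n}\Big(-\frac\alpha2+C\varepsilon+C|x|^{-\frac12}\Big).
\]
We fix first $\varepsilon$ small and then $r_2$ large, so that $\Lambda\geq 1$ and the right-hand side is negative. Then $\pm u-\beta$ has no interior maximum. For large $R$ we have $|u|\leq\beta$ on $S_{r_2}\cup S_R$, and hence in between. Together with Lemma \ref{lem:osc} this yields
\begin{align}\label{height}
|u|\leq C\text{ on }M_R,\quad |u|\leq\Lambda|x|^{-\alpha}\text{ for }|x|\geq r_2,\quad |du|\leq2\alpha\varepsilon\text{ on }S_R.
\end{align}

\subsubsection*{The gradient estimate}
In this step $\nabla$ and $\triangle$ refer to the graph $G$, and $(e_i)$ is an orthonormal frame of $G$. Let $W$ be a vector field on $\LL$, with tangential part $W^\top$, and put $w:=-\langle\eta,W\rangle$. Differentiating, and using the vacuum Codazzi equation $\dv K=dH$, we find
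\begin{align}
e_i(w)&=-K(e_i,W^\top)-\langle\eta,D_{e_i}W\rangle,\label{dw}\\
\begin{split}\label{lapw}
\triangle w&=|K|^2w-W^\top(H)-2\sum_{i,j}K_{ij}\langle D_{e_i}W,e_j\rangle\\
&\qquad-\sum_i\langle\eta,D^2_{e_i,e_i}W\rangle-H\langle\eta,D_\eta W\rangle.
\end{split}
\end{align}
We apply this to the functions
\[
v:=-\langle\eta,Z\rangle\geq1\qquad\text{and}\qquad\ell:=-\langle\eta,T\rangle>0.
\]
Since $T=NZ+Y$, they satisfy
\begin{align}\label{ellv}
|\ell-Nv|\leq|Y|_g\sqrt{v^2-1}.
\end{align}

With respect to the Riemannian metric $\fg+2Z^\flat\otimes Z^\flat$, the vectors $\eta$ and $e_i$ have length at most $\sqrt2\,v$, while $DZ$, $D^2Z$, $H$ and $dH$ are bounded. The eigenvalues of $K$ are at most $\sqrt{(n-1)/n}\,|K|+|H|$ in absolute value. Hence
\[
\frac{\triangle v}{v}\geq|K|^2-C(v|K|+v^2),\qquad|\nabla\log v|\leq\sqrt{\tfrac{n-1}{n}}\,|K|+Cv.
\]
As $(1+\frac1n)\frac{n-1}{n}=1-\frac1{n^2}$, it follows that
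\begin{align}\label{logv}
\triangle\log v\geq\frac1n|\nabla\log v|^2+\frac1{2n^2}|K|^2-Cv^2.
\end{align}
For $W=T$, the last three terms of \eqref{lapw} vanish, because $T$ is a Killing field of a Ricci flat metric. Moreover $T^\top(H)=-\ell\,\eta(H)$, because $T(H)=0$. Thus
\begin{align}\label{logl}
-\triangle\log\ell\geq|\nabla\log\ell|^2-|K|^2-Cv.
\end{align}
By \eqref{logv} and \eqref{logl}, the function $q:=2n^2\log v-\log\ell$ satisfies
\begin{align}\label{q}
\triangle q\geq c|\nabla q|^2-Cv^2.
\end{align}

On $G\cap P$ the vectors $\eta$, $Z$ and $T$ are tangent to $P$, so $Z^\top$ and $T^\top$ are tangent to $\partial G$. By \eqref{key}, the terms containing $K$ drop out of \eqref{dw} in the direction $\nu$. What remains is
\[
|\nu(v)|=|\langle\eta,D_\nu Z\rangle|\leq Cv,\qquad\nu(\ell)=\langle\nu,D_\eta T\rangle=-\fh(\eta,T)=k\ell.
\]
Hence $|\nu(q)|\leq C_1$ on $G\cap P$, with a uniform constant $C_1$. Fix $z\in C_c^\infty(M)$ with $\nu(z)>C_1$ on $P$, and for $\lambda\geq1$ let
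\[
\Psi:=q+\lambda t+z.
\]
Since $\nu(t)=0$, we have $\nu(\Psi)>0$, so the maximum of $\Psi$ on $G$ is not attained on $P$. Suppose that it is attained in the interior. We have $|\nabla t|^2=N^{-2}(v^2-1)$ and $|\nabla z|^2+|\triangle z|+|\triangle t|\leq Cv^2$. At the maximum $\nabla q=-\lambda\nabla t-\nabla z$, and so \eqref{q} gives
\[
0\geq\triangle\Psi\geq c\lambda^2(v^2-1)-C\lambda v^2,
\]
with $c$ and $C$ independent of $\lambda$. That is, $1-v^{-2}\leq C/\lambda$. By \eqref{ellv} we can fix $\lambda$ so large that this forces $v\leq2$ and $\ell\geq\frac12\inf N$. Then $q\leq C$ at the maximum point. If the maximum is attained over $S_R$, the same holds by \eqref{height}.

As $|t|=|u|\leq C$ on $G$, we conclude that $q\leq C$ everywhere. Since $\ell\leq Cv$ by \eqref{ellv}, this implies both
\begin{align}\label{grad}
v\leq C\qquad\text{and}\qquad c\leq\ell\leq C.
\end{align}

\subsubsection*{Existence and decay}
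We have $dt-du=-\eta^\flat/\ell$ and $F(x,du)=-N/\ell$. So by \eqref{grad}, $du$ is bounded and stays a definite distance away from $\partial\mathcal C_x$. Thus \eqref{BVP} is a uniformly elliptic equation in divergence form, with a conormal condition and a Dirichlet condition on disjoint boundary components. The H\"older estimates for the gradient (\cite[Chapter 13]{GT}, \cite[Chapter 10]{LU}) and Schauder theory now bound all derivatives of $u$. Hence the set of $s$ for which \eqref{BVP} has a spacelike solution is closed.

The linearized problem is $\psi\mapsto\dv_g(\partial_\xi^2F\cdot d\psi)$, with a conormal condition on $\partial M$ and a Dirichlet condition on $S_R$. It is uniquely solvable, so the set is also open. We obtain a solution for $s=1$ and every large $R$. Along a sequence $R\to\infty$, these solutions converge smoothly on compact sets to a spacelike function $u$ on $M$. Its graph is maximal and orthogonal to $P$, and $|u|\leq\Lambda|x|^{-\alpha}$ for $|x|\geq r_2$.

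Finally, consider $u_\varrho(y):=u(\varrho y)/\varrho$ on a fixed annulus as $\varrho\to\infty$. By \eqref{grad} and interior estimates, these functions are bounded in every $C^j$. By \eqref{AF}, they therefore solve uniformly elliptic linear equations whose coefficients are bounded, and whose right-hand sides are of size $\varrho^{1-n}$, in every $C^j$. Since $|u_\varrho|\leq C\varrho^{-\alpha-1}$ and $\alpha+1<n-1$, the Schauder estimates give $u=\OO(|x|^{-\alpha})$.
\end{proof}

\begin{Prop}[Staticity]\label{prop:static}
With respect to the time function $t-u$, the metric has the form \eqref{metric} with $Y=0$, and \eqref{AF} still holds. In particular, $T$ is timelike everywhere.
\end{Prop}
\begin{proof}
Let $g'$, $N'$ and $Y'$ be the metric, lapse and shift of the graph $G$ from Proposition \ref{prop:max}, so that $T=N'\eta+Y'$ with $N'=\ell>0$. The tangential part of the Killing equation is
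\begin{align}\label{killing}
2N'K+\mathcal L_{Y'}g'=0.
\end{align}
The decay of $u$ gives $g'=\delta+\OO(|x|^{2-n})$ and $Y'=\OO(|x|^{\frac32-n})$, and hence $K=\OO(|x|^{\frac12-n})$. Since $\dv K=dH=0$, we have
\[
\dv_{g'}\big(K(Y',\cdot)\big)=-N'|K|^2.
\]
We integrate this over $G$. The flux through $S_R$ tends to zero as $R\to\infty$. Along $\partial G$ both $T$ and $\eta$ are tangent to $P$, so $Y'$ is tangent to $\partial G$. The flux through $\partial G$ therefore vanishes by \eqref{key}. Thus $K=0$, and $Y'$ is a Killing field of $g'$ by \eqref{killing}.

The curvature of $g'$ is $\OO(|x|^{-n})$, so this Killing field satisfies $|\nabla^2Y'|\leq C|x|^{-n}|Y'|$. Integrating twice along radial lines from infinity gives
\[
\sup_{|x|\geq\varrho}|Y'|\leq C\varrho^{2-n}\sup_{|x|\geq\varrho}|Y'|.
\]
So $Y'$ vanishes near infinity, and therefore on all of the connected manifold $M$. It follows that $N'^2=N^2-|Y|_g^2$ and $g'=g+N'^{-2}\,Y^\flat\otimes Y^\flat$. These satisfy \eqref{AF}.
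\end{proof}

We drop the primes. The vacuum equations now read
\begin{align}\label{static}
N\Ric_g=\nabla^2N,\qquad\Scal_g=0,\qquad\triangle_gN=0.
\end{align}
Let $\Sigma$ be a component of $\partial M$, with induced metric $\sigma$ and second fundamental form $h$. Since $p=-N^2dt^2+\sigma$, the relations \eqref{umbilic} become
\begin{align}\label{bdry}
h=k\sigma,\qquad\nu(N)=kN,\qquad\Scal_\sigma-\frac{2\triangle_\sigma N}{N}=n(n-1)k^2.
\end{align}
The next lemma uses the Fermat metric in the manner of Galloway \cite{Greg}, compare \cite{CG1}.

\begin{lemma}\label{lem:k}
We have $k>0$ on every component of $\partial M$, and $N<1$ on $M$.
\end{lemma}
\begin{proof}
By \eqref{bdry}, $\partial M$ is totally geodesic for the metric $N^{-2}g$. Take $R$ so large that $S_R$ has positive mean curvature, and let $\gamma$ be an $N^{-2}g$-shortest curve in $M$ from $\Sigma$ to $S_R$. As the boundary is totally geodesic, $\gamma$ is a geodesic which is normal to $\Sigma$ and $S_R$ and does not meet $\partial M$ again.

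Hypersurfaces which are equidistant for $N^{-2}g$ move with normal speed $N$ with respect to $g$. By \eqref{static}, their $g$-mean curvature $\mathcal H$ evolves by $\partial_s\mathcal H=\mathcal H\,\nu(N)-N|h|^2$. Hence $\partial_s(\mathcal H/N)=-|h|^2\leq0$.

The equidistant hypersurfaces of $\Sigma$ and those of $S_R$ are smooth near the interior of $\gamma$. Let $\mathcal H_1$ and $\mathcal H_2$ be their mean curvatures in the direction $\dot\gamma$ at the midpoint of $\gamma$. The sum of the two distance functions is minimal along $\gamma$, so $\mathcal H_1\geq\mathcal H_2$. Therefore
\[
\frac{(n-1)k}{N}\bigg|_{\gamma\cap\Sigma}\geq\frac{\mathcal H_1}{N}\geq\frac{\mathcal H_2}{N}\geq\frac{\mathcal H_{S_R}}{N}\bigg|_{\gamma\cap S_R}>0.
\]
Thus $\nu(N)>0$ on $\partial M$, and the harmonic function $N$ has no maximum on $M$. As $N\to1$ at infinity, $N<1$.
\end{proof}

\begin{lemma}\label{lem:N}
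$N$ is constant on every component of $\partial M$.
\end{lemma}
\begin{proof}
We attach the Schwarzschild necks of \cite{CG1}. Where $N$ is not constant, their scalar curvature changes sign, but it is still positive in a spectral sense.

\subsubsection*{Attaching necks}
For each component $\Sigma$, take the Schwarzschild spacetime whose photon sphere has radius $r_*=\sqrt{1-2/n}\,/k$. Its doubled time slice is $ds^2+r(s)^2\Omega$, $s\in\R$, where $r$ is even and $r'=\pm\overline N$ is odd and harmonic. Let $r(s_*)=r_*$ with $s_*>0$, and put $a:=r/r_*$ and $\varphi:=r'/r'(s_*)$. Then $|\varphi|\leq1$ on $[-s_*,s_*]$, and
\begin{align}\label{match}
a(s_*)=\varphi(s_*)=1,\qquad a'(s_*)=\varphi'(s_*)=k,\qquad(a^{n-1}\varphi')'=0.
\end{align}
On the neck $[-s_*,s_*]\times\Sigma$ we define $\hat g:=ds^2+a^2\sigma$ and $\hat N:=\varphi\,N|_\Sigma$. The metric $\hat g$ would be scalar flat if $\sigma$ were $r_*^2\Omega$, which has scalar curvature $n(n-1)k^2$. So by \eqref{bdry},
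\begin{align}\label{neckscal}
\Scal_{\hat g}=a^{-2}\big(\Scal_\sigma-n(n-1)k^2\big)=\frac{2\triangle_\sigma N}{a^2N}.
\end{align}
Using Gaussian coordinates, we join two copies $M_\pm$ of $M$ by these necks, and put $\hat g:=g$ and $\hat N:=\pm N$ on $M_\pm$. By \eqref{bdry} and \eqref{match}, $\hat g$ and $\hat N$ are of class $C^{1,1}$ on the resulting manifold $X$.

For $0<\theta<1$ let
\[
U:=\frac{1+\theta\hat N}{1+\theta},\qquad\gamma:=U^{\frac4{n-2}}\hat g.
\]
By Lemma \ref{lem:k}, $U$ is positive, and on $X\setminus M_-$ it has a positive lower bound independent of $\theta$. The metric $\gamma$ is complete, and scalar flat outside the necks. By \eqref{AF}, both of its ends have mass $m\frac{1-\theta}{1+\theta}$; in $M_-$ one first rescales the coordinates.

\subsubsection*{The conformal energy}
Let $c_n:=\frac{4(n-1)}{n-2}>2$ and
\begin{align*}
Q(\psi)&:=\int_X\big(c_n|d\psi|_\gamma^2+\Scal_\gamma\psi^2\big)\,d\mu_\gamma\\
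&\phantom{:}=\int_X\big(c_nU^2|d\psi|_{\hat g}^2+\psi^2U(-c_n\triangle_{\hat g}U+\Scal_{\hat g}U)\big)\,d\mu_{\hat g}.
\end{align*}
On a neck, $\triangle_{\hat g}U=a^{-2}\triangle_\sigma U$ by \eqref{match}. Put $w:=U\psi$, and integrate by parts on a cross-section $\{s\}\times\Sigma$, using \eqref{neckscal}. Apart from the term $c_nU^2(\partial_s\psi)^2$, the cross-section contributes $a^{n-3}$ times
\[
\int_\Sigma\Big(c_n|dw|_\sigma^2+\frac{2\triangle_\sigma N}{N}w^2\Big)d\mu_\sigma=\int_\Sigma\Big((c_n-2)|dw|_\sigma^2+2N^2\big|d(w/N)\big|_\sigma^2\Big)d\mu_\sigma.
\]
If $N$ is constant on $\Sigma$, this equals $c_n\int_\Sigma U^2|d\psi|_\sigma^2\,d\mu_\sigma$. If not, it vanishes only for $w=0$. By Rellich's theorem it then dominates a multiple of $\|w\|_{H^1(\Sigma)}^2$, and hence of $\|\psi\|_{H^1(\Sigma)}^2$.

Let $B$ be the union of the necks of the second kind, and suppose that $B\neq\emptyset$. We have shown that
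\begin{align}\label{coercive}
Q(\psi)\geq\delta\bigg(\int_XU^2|d\psi|_{\hat g}^2\,d\mu_{\hat g}+\int_B\psi^2\,d\mu_{\hat g}\bigg)
\end{align}
with $\delta>0$ independent of $\theta$. For fixed $\theta$, we mollify $\gamma$ near the gluing hypersurfaces. The mollified metrics converge in $W^{2,j}$ for every finite $j$. By the Sobolev and Poincar\'e inequalities, they eventually satisfy \eqref{coercive} with $\delta/2$ in place of $\delta$. So we may assume that $\gamma$ is smooth and that $\Scal_\gamma$ has compact support.

By \eqref{coercive}, $Q$ has a minimizer $\psi$ among the functions for which $\psi-1$ lies in the completion of $C_c^\infty(X)$ in the Dirichlet norm. Replacing $\psi$ by $|\psi|$ and using the strong maximum principle, we see that $\psi>0$. The metric $\psi^{4/(n-2)}\gamma$ is complete and scalar flat.

In the two ends $\psi$ is harmonic, with expansions $1+A_\pm|x|^{2-n}+\dots$, so the masses change by $2A_\pm$. Integration by parts gives $Q(\psi)=-4(n-1)|\mathbb S^{n-1}|(A_++A_-)$. Theorem \ref{thm:PMT}, applied to both ends, thus yields
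\begin{align}\label{masses}
0\leq2m\,\frac{1-\theta}{1+\theta}-\frac{Q(\psi)}{2(n-1)|\mathbb S^{n-1}|}.
\end{align}
On the other hand, the Hardy and Poincar\'e inequalities on $X\setminus M_-$ bound $\int_B(1-\psi)^2$ by $C\int_XU^2|d\psi|^2$, with $C$ independent of $\theta$. So \eqref{coercive} gives
\[
|B|\leq2\int_B\psi^2+2\int_B(1-\psi)^2\leq CQ(\psi).
\]
This contradicts \eqref{masses} as $\theta\to1$. Hence $B=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Proposition \ref{prop:static} and Lemmas \ref{lem:k} and \ref{lem:N}, the hypotheses of Theorem \ref{thm:CG} are satisfied. This gives the isometry. The Schwarzschild photon sphere has mean curvature $\mathfrak H=nk=\sqrt{n(n-2)}/r_*$, where $r_*^{n-2}=nm$. This gives the formula for $m$.
\end{proof}

\section{Proof of the theorem on trapped light}\label{sec:trapped}
In the following proposition the metric may depend on time, and no field equations are imposed.

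\begin{Prop}\label{prop:winding}
Let $V$ be a compact, connected, simply connected $n$-manifold, $n\geq3$, with exactly two boundary components $\partial_\pm V$. Let $\fg$ be a Lorentzian metric on $\R\times V$ for which $dt$ is timelike. Suppose that the boundaries $P_\pm:=\R\times\partial_\pm V$ are timelike and strictly trapping, and that each can be reached from the other by a future directed timelike curve. Then:
\begin{enumerate}
\item[(i)] There are null geodesics which remain in $\R\times V$ for all $t\in\R$.
\item[(ii)] If all of them lie in a connected, properly embedded timelike hypersurface $P$ disjoint from $P_\pm$, then $P$ is a photon surface.
\end{enumerate}
\end{Prop}
\begin{proof}
Extend $\fg$ slightly beyond the boundary. Let $\mathcal S$ be the bundle of future null directions over $\R\times V$. Its fiber is $\mathbb S^{n-1}$, so $\mathcal S$ is simply connected. We parametrize null geodesics by $t$. As $V$ is compact, each of them exists until it leaves $\R\times V$.

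For a direction in $\mathcal S$, let $\tau_1,\tau_2\in[0,\infty]$ be the times for which its geodesic stays in $\R\times V$ towards the future and towards the past. A null geodesic tangent to $P_\pm$ lies outside $\R\times V$ just before and just after the point of contact. Geodesics coming from the interior therefore cross the boundary transversally, and $\tau_1$ and $\tau_2$ are continuous.

Put $f_j:=\pm(1+\tau_j)^{-1}$ if the corresponding exit is through $P_\pm$, and $f_j:=0$ if $\tau_j=\infty$. Then $f=(f_1,f_2):\mathcal S\to\R^2$ is continuous. Its zero set $\Gamma$ consists of the directions of the geodesics in (i).

\subsubsection*{Rays crossing the region}
Fix a point of $P_-$ from which $P_+$ can be reached. Causal curves are uniformly Lipschitz on bounded $t$-intervals, so there is one from this point which arrives at $P_+$ earliest. Consider its segment after the last contact with $P_-$. If this segment were not a null geodesic, its final part could be deformed into a timelike curve, and $P_+$ could be reached earlier. Hence there is a null geodesic $\gamma_+$ from $P_-$ to $P_+$. In the same way we find a null geodesic $\gamma_-$ from $P_+$ to $P_-$.

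\subsubsection*{A loop with winding number one}
Over each of $P_\pm$, the directions which leave $\R\times V$ or are tangent to the boundary form a connected set, on which $f_1=\pm1$. The directions which enter or are tangent also form a connected set, on which $f_2=\pm1$. We compose a loop in $\mathcal S$ from four arcs.
\begin{enumerate}
\item Follow $\gamma_+$, and then leaving directions over $P_+$ up to a tangent direction. Here $f_1>0$.
\item Follow entering directions over $P_+$ up to the initial direction of $\gamma_-$. Here $f_2>0$.
\item Follow $\gamma_-$, and then leaving directions over $P_-$ up to a tangent direction. Here $f_1<0$.
\item Follow entering directions over $P_-$ up to the initial direction of $\gamma_+$. Here $f_2<0$.
\end{enumerate}
Along this loop, $f$ winds once around the origin. The loop is contractible, so $\Gamma\neq\emptyset$. This proves (i).

\subsubsection*{Trapping on a hypersurface}
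In the situation of (ii), $\Gamma$ is contained in the set $\mathcal Q$ of null directions tangent to $P$. This is an $\mathbb S^{n-2}$-bundle over $P$, and thus a connected, properly embedded submanifold of codimension two in $\mathcal S$. Push the loop slightly into the interior of $\mathcal S$ and off $\mathcal Q$, and span it by a disc transverse to $\mathcal Q$.

The winding number of $f$ along the loop is the sum of its winding numbers along small meridians of $\mathcal Q$ at the finitely many intersection points. So one of these is non-zero. As $\mathcal Q$ is connected, all its meridians are homotopic in $\mathcal S\setminus\mathcal Q$ up to orientation. Hence $f$ has non-zero winding number on arbitrarily small loops near every point of $\mathcal Q$, and so it vanishes on all of $\mathcal Q$. Every null geodesic tangent to $P$ is therefore of the kind described in (i), and by assumption lies in $P$.
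\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:thick}]
Let $V=M_R$ with $R$ large. This is a deformation retract of $M$, and hence simply connected. By \eqref{AF}, the cylinder $\R\times S_R$ is timelike, and strictly trapping with respect to the normal pointing into $V$, just as in Minkowski space. Condition (c) of Definition \ref{def:ext} provides the required timelike curves. So Proposition \ref{prop:winding}(i) yields trapped light rays.

If all trapped rays lie in $P$, we take $R$ so large that $P$ lies in the interior of $\R\times V$. Then $P$ is a photon surface by Proposition \ref{prop:winding}(ii), and Theorem \ref{thm:main} applies to the exterior bounded by $P$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Bartnik} R. Bartnik, \emph{Existence of maximal surfaces in asymptotically flat spacetimes}, Commun. Math. Phys. \textbf{94} (1984), 155--175.

\bibitem{BS} R. Beig and W. Simon, \emph{The stationary gravitational field near spatial infinity}, Gen. Relativ. Gravit. \textbf{12} (1980), 1003--1013.

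\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, arXiv:2604.08473.

\bibitem{BMuA} G. L. Bunting and A. K. M. Masood-ul-Alam, \emph{Nonexistence of multiple black holes in asymptotically Euclidean static vacuum space-time}, Gen. Relativ. Gravit. \textbf{19} (1987), 147--154.

\bibitem{CGM} E. Caponio, A. V. Germinario, and A. Masiello, \emph{A unified framework for photon and massive particle hypersurfaces in stationary spacetimes}, arXiv:2602.11883.

\bibitem{Ced} C. Cederbaum, \emph{Uniqueness of photon spheres in static vacuum asymptotically flat spacetimes}, arXiv:1406.5475.

\bibitem{CCF} C. Cederbaum, A. Cogo, and A. Fehrenbach, \emph{Uniqueness of equipotential photon surfaces in 4-dimensional static vacuum asymptotically flat spacetimes for positive, negative, and zero mass -- and a new partial proof of the Willmore inequality}, arXiv:2407.21522.

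\bibitem{CG1} C. Cederbaum and G. J. Galloway, \emph{Uniqueness of photon spheres via positive mass rigidity}, Commun. Anal. Geom. \textbf{25} (2017), 303--320.

\bibitem{CG2} C. Cederbaum and G. J. Galloway, \emph{Photon surfaces with equipotential time-slices}, J. Math. Phys. \textbf{62} (2021), 032504.

\bibitem{CJ} C. Cederbaum and S. Jahns, \emph{Geometry and topology of the Kerr photon region in the phase space}, Gen. Relativ. Gravit. \textbf{51} (2019), 79.

\bibitem{CW} P. T. Chru\'sciel and R. M. Wald, \emph{Maximal hypersurfaces in stationary asymptotically flat spacetimes}, Commun. Math. Phys. \textbf{163} (1994), 561--604.

\bibitem{CVE} C.-M. Claudel, K. S. Virbhadra, and G. F. R. Ellis, \emph{The geometry of photon surfaces}, J. Math. Phys. \textbf{42} (2001), 818--838.

\bibitem{Conley} C. Conley, \emph{Isolated Invariant Sets and the Morse Index}, CBMS Regional Conference Series 38, Amer. Math. Soc., 1978.

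\bibitem{CBH} P. V. P. Cunha, E. Berti, and C. A. R. Herdeiro, \emph{Light-ring stability for ultracompact objects}, Phys. Rev. Lett. \textbf{119} (2017), 251102.

\bibitem{CH} P. V. P. Cunha and C. A. R. Herdeiro, \emph{Stationary black holes and light rings}, Phys. Rev. Lett. \textbf{124} (2020), 181101.

\bibitem{ER} R. Emparan and H. S. Reall, \emph{A rotating black ring solution in five dimensions}, Phys. Rev. Lett. \textbf{88} (2002), 101101.

\bibitem{Greg} G. J. Galloway, \emph{On the topology of black holes}, Commun. Math. Phys. \textbf{151} (1993), 53--66.

\bibitem{GK} D. V. Gal'tsov and K. V. Kobialko, \emph{Completing characterization of photon orbits in Kerr and Kerr--Newman metrics}, arXiv:1901.02785.

\bibitem{GT} D. Gilbarg and N. S. Trudinger, \emph{Elliptic Partial Differential Equations of Second Order}, 2nd ed., Springer, 1983.

\bibitem{Jahns} S. Jahns, \emph{Photon sphere uniqueness in higher-dimensional electrovacuum spacetimes}, Class. Quantum Grav. \textbf{36} (2019), 235019.

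\bibitem{KM} D. Kennefick and N. \'O Murchadha, \emph{Weakly decaying asymptotically flat static and stationary solutions to the Einstein equations}, Class. Quantum Grav. \textbf{12} (1995), 149.

\bibitem{LU} O. A. Ladyzhenskaya and N. N. Ural'tseva, \emph{Linear and Quasilinear Elliptic Equations}, Academic Press, 1968.

\bibitem{Lambert} B. Lambert, \emph{Construction of maximal hypersurfaces with boundary conditions}, arXiv:1408.5309.

\bibitem{Raulot} S. Raulot, \emph{A spinorial proof of the rigidity of the Riemannian Schwarzschild manifold}, arXiv:2009.09652.

\bibitem{Schoen} R. Schoen, \emph{Variational theory for the total scalar curvature functional for Riemannian metrics and related topics}, Lecture Notes in Math. 1365, Springer, 1989, 120--154.

\bibitem{SY} R. Schoen and S.-T. Yau, \emph{On the proof of the positive mass conjecture in general relativity}, Commun. Math. Phys. \textbf{65} (1979), 45--76.

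\bibitem{SW} D. Sudarsky and R. M. Wald, \emph{Mass formulas for stationary Einstein--Yang--Mills black holes and a simple proof of two staticity theorems}, Phys. Rev. D \textbf{47} (1993), R5209.

\bibitem{Yoshino} H. Yoshino, \emph{Uniqueness of static photon surfaces: Perturbative approach}, Phys. Rev. D \textbf{95} (2017), 044047.

\bibitem{YIST} H. Yoshino, K. Izumi, T. Shiromizu, and Y. Tomikawa, \emph{Extension of photon surfaces and their area: Static and stationary spacetimes}, Prog. Theor. Exp. Phys. (2017), 063E01.

\end{thebibliography}
\end{document}
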